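\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{quest}{Question}
\newtheorem*{thm*}{Theorem}
\newtheorem{dfn}{Definition}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\bQp}{\bar{\mathbb{Q}}_p}
\newcommand{\bZp}{\bar{\mathbb{Z}}_p}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}_p}
\newcommand{\bY}{\mathbb{Y}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\WD}{WD}
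\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Crystalline Lifts Modulo $p^n$ and a Variant of the Berger--Liu Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that crystalline, and even de Rham, lifts of mod $p^n$ Galois
representations are exceptional. For every $p$-adic field $K$, every
non-abelian split connected reductive group $G$ and every coefficient field
other than $\Qp$, the de Rham representations of all weights together are
nowhere dense among the Hodge--Tate regular $G$-valued representations of $G_K$.
We give an application to number fields. The method also yields a form of
Fontaine's conjecture on limits of crystalline representations, for families,
which needs no bound on the weights.
\end{abstract}

\section{Introduction}

Throughout, $p$ is any prime, $K$ is a $p$-adic field, and $G$ is a split
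connected reductive group over $\bZ_p$ which is not a torus. The coefficient
field is a finite extension $E$ of $\Qp$ inside $\bQp\subset\bC$.

\subsection{}
Call $\rho:G_K\to G(\bZp)$ a \textit{de Rham limit} if $\rho\bmod p^n$ has a
de Rham lift to $G(\bZp)$ for every $n$. Nothing is assumed about the weights,
inertial types or coefficient fields of the lifts. When the weights stay
bounded, limits are governed by the following theorem, conjectured by Fontaine.

\begin{thm*}[Berger \cite{Be04}, Liu \cite{Liu07}]
A $p$-adic limit of crystalline representations whose Hodge--Tate weights lie
in a fixed interval is crystalline.
\end{thm*}

Gao \cite{Ga19} allows the weights to grow logarithmically. With no bound the
statement is false. For example, if $\chi$ is the cyclotomic character of
$G_{\Qp}$, a non-split extension of $1$ by $\chi^{-1}$ is not de Rham, but it
is a limit of crystalline extensions of $1$ by $\chi^k$, $k\ge2$. See
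\cite{CGY21} for irreducible limits which are not crystalline.

Our first result is that the theorem survives in families. Let $X$ be the rigid
generic fibre of the framed deformation ring of a $G$-valued residual
representation of $G_K$.

\begin{thm}[\ref{thm:rigid}]\label{thm:A}
Let $X^{\mathrm{cr}}\subset X$ be a potentially crystalline deformation space
with regular Hodge--Tate cocharacters. Outside a countable union of nowhere
dense analytic subsets, every $\rho\in X^{\mathrm{cr}}$ has the following
property: any irreducible analytic family of de Rham limits which passes
through $\rho$ is contained in $X^{\mathrm{cr}}$.
\end{thm}

The example above shows that some points, such as $1\oplus\chi^{-1}$, must be
excluded. The closest earlier statement is \cite[Theorem 2.5.1]{BCh09}, in which
the deformation is assumed to be trianguline and Hodge--Tate.

\subsection{}
Lin \cite{Lin20} asks whether every $G$-valued mod $p$ representation of $G_K$
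has a crystalline lift, and constructs Hodge--Tate regular crystalline lifts of
the $G$-completely reducible ones. For $\GL_N$, Emerton and Gee \cite{EG23}
lift all mod $p$ representations. Local lifts of this kind are the input to the
construction of geometric Galois representations in \cite{FKP21}. Nikoloski and
Patrikis \cite{NP26} have extended that construction to representations modulo
$p^n$, and there the existence of regular de Rham local lifts is a hypothesis.

Modulo $p^n$ there are two evident obstructions. There may be no lift to
characteristic $0$, and the Sen weights of the lifts may be far from $\bZ$.
The lifting problem therefore takes the following form.

\begin{quest}\label{quest}
Suppose $\rho_n:G_K\to G(\cO_E/p^n)$ has a Hodge--Tate regular lift. Does it
have a crystalline lift, or at least a de Rham lift, of some weight?
\end{quest}

For a torus every Hodge--Tate representation is de Rham. For $\GL_N$ the
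crystalline points are Zariski dense in $X$ \cite{BIP23}. Nevertheless, the
answer is negative for every non-abelian $G$, and it is negative on a dense open
set.

\begin{thm}[\ref{thm:local}]\label{thm:B}
Assume $E\ne\Qp$.
\begin{itemize}
\item In the space of Hodge--Tate regular representations $G_K\to G(\cO_E)$,
with the topology of congruences, the de Rham representations are nowhere dense.
The same holds with $\bZp$ in place of $\cO_E$.
\item Let $\rho:G_K\to G(\cO_E)$ be de Rham and Hodge--Tate regular, and let
$n\ge1$. There exist a Hodge--Tate representation $\rho':G_K\to G(\cO_E)$ with
the same Hodge--Tate cocharacters, and an integer $m$, such that
$\rho'\equiv\rho\bmod p^n$ and $\rho'\bmod p^m$ has no de Rham lift to $G(\bZp)$.
\end{itemize}
\end{thm}

The failure is also visible globally. Near a geometric representation with
vanishing adjoint Selmer group, subject to a local condition at one place, we
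find odd, finitely ramified, Hodge--Tate regular representations whose
reductions modulo $p^m$ have no geometric lift of any level and any weight
(Theorem \ref{thm:global}).

We do not describe the set of de Rham limits completely, and we do not treat
$E=\Qp$. The first assertion of Theorem \ref{thm:B} concerns all regular weights
taken together, not the space of one fixed weight.

\subsection{}
The obstruction comes from Berger's connection on the $(\varphi,\Gamma)$-module
\cite{Be02}. Its local solutions satisfy the Dwork--Robba bound when the
representation is de Rham. This bound does not involve the weights, so it passes
to limits. On the other hand, in a family through a de Rham point the Taylor
coefficients of the solutions are multiple polylogarithms, which grow too fast
unless certain residues are jointly nilpotent. A symplectic dimension count
shows that at a general potentially crystalline point these residues must then
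vanish.

\section{Logarithmic growth in families}

This section contains the analysis; no Galois representation appears in it.
A series $\sum a_jx^j$ with coefficients in a finite-dimensional $\bC$-algebra
has \textit{order $\le\alpha$} if $|a_j|=O(j^\alpha)$. For $\alpha\ge0$ this is
preserved under multiplication by bounded series.

Fix distinct roots of unity $x_1,\dots,x_l\in\bC$ of order prime to $p$, and put
$\omega_i=dx/(x-x_i)$.

\subsection{Polylogarithms}
The next lemma is an instance of Dwork's principle that logarithmic growth is
measured by Frobenius slopes (see \cite{CT09}). We give a direct proof.

\begin{lem}\label{lem:polylog}
Let $N_1,\dots,N_l$ be elements of a finite-dimensional $\bC$-algebra, and let
$k\ge1$. Suppose all words of length $k+1$ in the $N_i$ vanish, and some word of
length $k$ does not. If the solution of $dY=(\sum N_i\omega_i)Y$, $Y(0)=1$, has
order $\le\alpha$, then $\alpha\ge k$.
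\end{lem}

\begin{proof}
We have $Y=\sum_wN_wL_w$, where $w$ runs over words in $1,\dots,l$, and
$L_\emptyset=1$, $L_{iw}=\int_0^x\omega_iL_w$. The coefficient $\ell_w(j)$ of
$x^j$ in $L_w$ satisfies
\begin{equation}\label{eq:rec}
\ell_{iw}(0)=0,\qquad
\ell_{iw}(a)=-\frac1a\sum_{0\le b<a}x_i^{\,b-a}\,\ell_w(b)\quad(a>0).
\end{equation}
Choose a power $Q>1$ of $p$ with $x_i^Q=x_i$ for all $i$. Then $x_i^a$ makes
sense for $a\in\Lambda:=\bZ[1/Q]$, and depends only on the class of $a$ in
$\Lambda/(Q-1)=\bZ/(Q-1)$. Define $c_w:\Lambda_{\ge0}\to\bC$ by the same
recursion, with $a,b$ now in $\Lambda$ and $c_\emptyset$ the indicator function
of $0$.

Unfolding the recursion writes $c_w(a)$ as a sum over chains
$a=a_1>\dots>a_{|w|}>0$ in $\Lambda$, with terms of absolute value
$|a_1\cdots a_{|w|}|^{-1}$. On a bounded interval of $\Lambda_{>0}$ the function
$|b|^{-1}$ is bounded, and exceeds a given $\varepsilon>0$ only finitely often.
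So the sum converges, and $c_w$ is summable on bounded intervals. The chains
contained in $Q^{-n}\bZ$ contribute $Q^{n|w|}\ell_w(Q^na)$. Writing
$Y=\sum Y_jx^j$, we get
$$\lim_{n\to\infty}Q^{nk}\,Y_{Q^na}=\sum_{|w|=k}N_w\,c_w(a).$$
If $\alpha<k$ the left side is $0$. It therefore suffices to show that the $c_w$
with $|w|=k$ are linearly independent.

We use induction, starting from $k=0$. By \eqref{eq:rec}, a linear relation reads
$$\sum_ix_i^{-a}\sum_{0\le b<a}x_i^{\,b}f_i(b)=0\qquad\text{for all }a>0,$$
where the $f_i$ are linear combinations of the $c_w$ with $|w|=k-1$. Fix
$b\in\Lambda_{\ge0}$ and $u\in\bZ/(Q-1)$. The elements of $\Lambda$ in the class
$u$ are dense in $\mathbb R$. Let $a$ tend to $b$ in the real topology within
this class, first from the right and then (if $b>0$) from the left. Subtracting
the two limits gives $\sum_ix_i^{\,b-u}f_i(b)=0$. As $u$ is arbitrary and the
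$x_i$ are distinct, $f_i(b)=0$. So the relation is trivial.
\end{proof}

\subsection{Formal families}
For small $\varepsilon>0$, let
$$\Omega=\{|x|<1+\varepsilon,\ \ |x-x_i|>1-\varepsilon\ \text{ for all } i\}.$$
Its first de Rham cohomology has basis $\omega_1,\dots,\omega_l$, dual to the
residues $\res_i$ along the annuli around the $x_i$. Consider a connection
$d-\eta$, where $\eta=\sum_m\eta_ms^m$ and the $\eta_m$ are square matrices of
analytic $1$-forms on $\Omega$. Let $Y$ solve $dY=\eta Y$, $Y|_{x=0}=1$. Say
that the connection is \textit{$e$-moderate} if there is an $\alpha\ge0$ such
that, for every $m$, the coefficient of $s^m$ in $Y$ has order $\le\alpha+m/e$.
Functions on $\Omega$ are bounded on the disc $|x|<1$, so this property is
unaffected by a change of basis over $\cO(\Omega)[[s]]$.

\begin{lem}\label{lem:formal}
Suppose $d-\eta$ is $e$-moderate and
$\eta\equiv\nu\omega_1+s^h\eta_h\bmod s^{h+1}$, where $\nu$ is a constant
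nilpotent matrix and $1\le h<e$.

(1) If $\nu=0$, the matrices $\res_i\eta_h$ generate a nilpotent associative
algebra.

(2) In general, $\res_i\tr(\nu\eta_h)=0$ for $i\ne1$.
\end{lem}

\begin{proof}
Since $\operatorname{ad}\nu$ is nilpotent, every matrix of $1$-forms on $\Omega$
can be written as $\sum n_i\omega_i+dg-[\nu,g]\omega_1$ with constant matrices
$n_i$. Write $\eta_h$ in this way. Successive changes of basis $1+s^mg$, for
$m\ge h$, then bring $\eta$ to the form $\sum N_i\omega_i$, where the $N_i$ have
entries in $\bC[[s]]$ and
$$N_1\equiv\nu+s^hn_1,\qquad N_i\equiv s^hn_i\ \ (i\ne1)\pmod{s^{h+1}}.$$
Let $\mathcal S=\{n_1,\dots,n_l\}$ if $\nu=0$, and
$\mathcal S=\{\nu,n_2,\dots,n_l\}$ otherwise. If a word of length $k$ in
$\mathcal S$ is nonzero, the corresponding word in the $N_i$ is nonzero modulo
$s^{hk+1}$. The $N_i$ generate a nilpotent algebra modulo $s^{hk+1}$, so Lemma
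\ref{lem:polylog} gives $k\le\alpha+hk/e$. This bounds $k$. Hence $\mathcal S$
generates a nilpotent algebra.

If $\nu=0$ then $n_i=\res_i\eta_h$, which proves (1). For (2), note that
$\tr(\nu\eta_h)=\sum\tr(\nu n_i)\omega_i+d\tr(\nu g)$, and that $\nu n_i$ is
nilpotent for $i\ne1$.
\end{proof}

\subsection{Rational points of a disc}
To keep the coefficient field fixed, we need to pass from bounds on $\cO_E$ to
bounds on Taylor coefficients. The following estimate can also be read off from
Amice's interpolation theorem \cite{Am64}.

\begin{lem}\label{lem:amice}
Let $e=[E:\Qp]$, $C\ge1$ and $\alpha\ge0$. Let $F_j\in\bC\langle s\rangle$,
$j\ge1$, have Gauss norm $\le C^j$ and satisfy $|F_j|\le Cj^\alpha$ on $\cO_E$.
Then for each $m$, the coefficient of $s^m$ in $F_j$ is $O(j^{\alpha+m/e})$.
\end{lem}

\begin{proof}
Let $\varpi$ be a uniformizer of $E$. The residue field of $E$ has
$P=|\varpi|^{-e}$ elements. Put $\lambda=-\log|\varpi|$ and $b=\log(Cj^\alpha)$.
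We may assume $F_j\ne0$. For a closed disc $B$ of radius $|\varpi|^i$ with centre
in $\cO_E$, let $u(B)=\log\sup_B|F_j|$, and let $z(B)$ be the number of zeros of
$F_j$ in $B$.

Among the $P$ residue discs of $B$ which meet $\cO_E$, one contains at most
$z(B)/P$ zeros. It contains a disc $B'$ of radius $|\varpi|^{i+1}$, with centre
in $\cO_E$, such that $z(B')\le z(B)/P$ and $u(B')\ge u(B)-\lambda z(B)/P$.
Iterating, we converge to a point of $\cO_E$, and we obtain
$u(B)-b\le\lambda z(B)/(P-1)$. If $i\ge1$, the disc $B^+\supset B$ of radius
$|\varpi|^{i-1}$ has $u(B^+)\ge u(B)+\lambda z(B)$. Therefore
$$u(B^+)-b\ge P\,(u(B)-b).$$
It follows that $u(B)\le b+P^{-i}j\log C$. Choose $i$ with $j\le P^i<Pj$. Then
$|F_j|\le C^2j^\alpha$ for $|s|\le(Pj)^{-1/e}$, and Cauchy's estimate applies.
\end{proof}

\section{An obstruction to de Rham lifts}

Fix a faithful representation $V$ of $G$, of dimension $d$. Its trace form
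$\kappa$ on $\fg=\operatorname{Lie}G$ is nondegenerate in characteristic $0$.
The de Rham limits in $X(\bQp)$ form the closure of the set of de Rham points.
By an \textit{arc} we mean a morphism $\gamma$ from the closed unit disc, with
coordinate $s$, to $X$. The facts about $X$ that we use are collected in
Appendix \ref{app}.

\subsection{Berger's connection}\label{sec:berger}
We recall results of \cite[\S\S3--5]{Be02}; for families see \cite{BC08} and
\cite[\S2.2]{KPX14}. Let $L/K$ be a finite Galois extension. The cyclotomic
Robba ring of $L$ is a ring of Laurent series in a variable $T$ over the maximal
unramified subfield of $L(\mu_{p^\infty})$. Embed that subfield in $\bC$, and
let $\bY$ be the annulus $0<v_p(T)\le r$ over $\bC$. Here $r$ is small, and is
decreased when necessary. Fontaine's element $t$ is a function on $\bY$ with
simple zeros. Let $q$ be the size of the residue field of $K$.

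\begin{itemize}
\item[(D1)] A representation $W$ of $G_K$ over $E$ gives a vector bundle $D(W)$
on $\bY$. Differentiating the action of $\Gamma$ gives a connection $\nabla$
with logarithmic poles at the zeros of $t$. The functor $D$ is an exact tensor
functor. It extends to families over an affinoid, compatibly with base change.

\item[(D2)] The inertia group $I_K$ acts on $\bY$, preserving $v_p(T)$. A
Frobenius element, combined with a power of $\varphi$, gives a finite \'etale map
$\phi$ of degree $q$ which multiplies $v_p(T)$ by $q$. Both act horizontally and
functorially on $D(W)$.

\item[(D3)] A \textit{fundamental annulus} is an annulus
$\bA=\{r'/q<v_p(T)<r'\}$, with $r'\le r/2$ rational, such that $t$ has no zero on
the two boundary circles. The zeros of $t$ in $\bA$ form one $I_K$-orbit for each
embedding $\sigma:K\to\bC$, with stabilizers contained in $I_L$. Choose a point
$y_\sigma$ in each orbit, and let $m_\sigma$ be the size of the orbit.

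\item[(D4)] The completion of $D(W)$ at $y_\sigma$ is the $\sigma$-component of
$D^+_{\mathrm{dif}}(W)$, and the residue of $\nabla$ is the Sen operator. The
representation $W$ is de Rham if and only if $\nabla$ has a basis of formal
meromorphic solutions at every zero of $t$. In that case the solution space at
$y_\sigma$, filtered by order of vanishing, is $D_{\dR}(W)_\sigma$.

\item[(D5)] If $W|_{G_L}$ is semistable, there is a tensor isomorphism
$$D(W)[1/t]\cong\bigl(\WD(W)\otimes\cO_\bY[1/t],\ d-\nu\,dT/T\bigr),$$
where $\nu$ is the monodromy operator up to a nonzero constant. The actions of
$I_K$ and $\phi$ on the horizontal sections are those of the Weil--Deligne
representation.
\end{itemize}

For the rest of this section $\rho\in X(E)$ is de Rham and Hodge--Tate regular,
and $L$ is chosen so that $\rho|_{G_L}$ is semistable. Trivialize the fibre
functor $\WD$ over $\bC$. Then $I_K$ acts by a homomorphism $\tau:I_K\to G(\bC)$,
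$\phi$ acts by an element $\Phi\in G(\bC)$, and $\nu\in\fg_{\bC}$.

\subsection{A bound which is independent of the weights}
We use the theorem of Dwork and Robba (\cite{DR80}, \cite[IV.3]{DGS94}) in the
following form. If a $d\times d$ matrix $M$ is analytic and bounded by $C\ge1$ on
$|x|<1$, and the solution $Y=\sum Y_jx^j$ of $Y'=MY$, $Y_0=1$, converges on
$|x|<1$, then $|Y_j|\le(Cj)^{d-1}$ for $j\ge1$.

\begin{prop}\label{prop:bound}
If $r$ is small enough and $\bA$ is a fundamental annulus, there is an affinoid
neighbourhood $U$ of $\rho$ in $X$, and a basis of $D(V)$ over $\bA\times U$,
with the following property. Let $\{|x|<1\}$ be an open disc in $\bA$ on which
$t$ has no zero, and let $\sum Y_jx^j$ be the fundamental solution matrix with
$Y_0=1$. There is a constant $C$ such that, for all $j\ge1$,
$$|Y_j|\le C^j\ \text{ on }U,\qquad
|Y_j(\rho')|\le Cj^{d-1}\ \text{ for every de Rham limit }\rho'\in U.$$
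\end{prop}

\begin{proof}
Take $r$ rational and such that $t$ has no zero with $v_p(T)=r$. Vector bundles
on a closed annulus are free. So for $U$ small, $D(V)$ is free over
$\{r'/q\le v_p(T)\le r\}\times U$; fix a basis.

For $\rho'\in U$ and $0<u\le r$, let $p^{-f_{\rho'}(u)}\le1$ be the intrinsic
generic radius of convergence of $\nabla$ on the circle $v_p(T)=u$. By (D5),
$f_\rho(r)=0$. Up to an additive constant, $f_{\rho'}(r)$ is
$\inf_j\frac1j\log_p\|\nabla_{d/dT}^j\|$, and each operator norm is continuous in
$\rho'$. So we can shrink $U$ to arrange
\begin{equation}\label{eq:small}
f_{\rho'}(r)<r/(2\cdot d!)\qquad\text{for all }\rho'\in U.
\end{equation}

Let $\rho'\in U$ be de Rham. By (D4) we can modify $D(V_{\rho'})$ at the zeros of
$t$ so that the connection has no poles. The result is Berger's $N_{\dR}$, which
has a Frobenius structure. Hence $f_{\rho'}$ is convex and piecewise affine with
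slopes in $\frac1{d!}\bZ$ \cite[Theorem 11.3.2]{Ke10}, and $f_{\rho'}(u)\to0$ as
$u\to0$ \cite[Theorem 17.2.1]{Ke10}. If $f_{\rho'}$ were positive somewhere on
$(0,r/2]$, its slopes on $[r/2,r]$ would be at least $1/d!$, against
\eqref{eq:small}. So $f_{\rho'}=0$ on $(0,r/2]$. By Dwork's transfer theorem
\cite[\S9.6]{Ke10}, $N_{\dR}$ is trivial on every open disc in $\bA$. In
particular $\sum Y_j(\rho')x^j$ converges on $|x|<1$.

As $|t|$ is constant on our disc, the connection matrix is bounded on
$\{|x|<1\}\times U$. This gives the first estimate. With the Dwork--Robba theorem
it gives the second at de Rham points, with a uniform constant. The $Y_j$ are
continuous, so the second estimate holds at de Rham limits too.
\end{proof}

\subsection{Residues}\label{sec:res}
Let $G_K$ act on $\fg$ through $\Ad\rho$. A class $c\in H^1(K,\fg)$ defines an
extension of $E$ by $\fg$. Apply $D$, lift the section $1$, and apply $\nabla$.
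We get a logarithmic $1$-form $\omega_c$ with values in $D(\fg)$. Modulo
$\nabla D(\fg)$ it is well defined, linear in $c$, and invariant under $I_K$ and
$\phi$.

At a zero $y$ of $t$, write $\omega_c$ in a basis of formal solutions and let
$N_y(c)$ be its residue. Put $N_\sigma=N_{y_\sigma}$. Since $\rho$ is regular,
$\fb_\sigma=\Fil^0D_{\dR}(\fg)_\sigma$ is a Borel subalgebra, with nilradical
$\fn_\sigma=\Fil^1$. By (D4) the completion of $D(\fg)$ at $y_\sigma$ is
$\sum_it^{-i}\Fil^i[[t]]$. Therefore $N_\sigma(c)\in\fb_\sigma$, and its image in
$\fb_\sigma/\fn_\sigma$ is the derivative of the Sen weights in the direction
$c$. The map
\begin{equation}\label{eq:N}
N=(N_\sigma)_\sigma:H^1(K,\fg)\otimes_E\bC\longrightarrow
\textstyle\bigoplus_\sigma\fb_\sigma
\end{equation}
records the image of $c$ in $H^1(K,B_{\dR}\otimes\fg)$. In other words it is the
dual exponential, up to normalization. Its kernel is $H^1_g(K,\fg)\otimes_E\bC$.

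Suppose now that $\rho$ is potentially crystalline, that is, $\nu=0$. By (D5),
$\omega_c$ is a meromorphic form with values in $\fg_{\bC}$, and we regard the
$\fb_\sigma$ as subalgebras of $\fg_{\bC}$. Let $\Sigma$ consist of the zeros of
$t$ in $\bA$ together with the point $T=0$. Define $N_0=N_0(c)$ to be the residue
of $\omega_c$ along the inner boundary circle of $\bA$. For $\fs\subset\Sigma$
put $N_\fs=\sum_{y\in\fs}N_y$. The residue along the outer circle is $N_\Sigma$,
and $\phi$ maps the outer circle onto the inner one with degree $q$. So the
invariance of $\omega_c$ gives, for $g\in I_K$,
\begin{equation}\label{eq:inv}
N_{gy_\sigma}=\Ad\tau(g)\,N_\sigma,\qquad N_0=\Ad\tau(g)\,N_0,\qquad
N_\Sigma=q\Ad(\Phi)N_0.
\end{equation}

We borrow some terminology from \cite{DDMM23}. A \textit{cluster} is a nonempty
intersection of $\Sigma$ with a closed disc in $\bC$. The \textit{children} of a
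cluster with at least two points are its maximal proper subclusters; they
partition it.

\begin{dfn}
A family $(N_y)_{y\in\Sigma}$ in $\fg_{\bC}$ is \textit{cluster-nilpotent} if,
for every cluster with at least two points, the elements $N_\fs$ attached to its
children $\fs$ lie in the nilradical of a single Borel subalgebra.
\end{dfn}

This condition is Zariski closed, because the flag variety is proper.

\begin{prop}\label{prop:main}
Let $\gamma$ be an arc over $E$ with $\gamma(0)=\rho$, such that $\gamma(s)$ is a
de Rham limit for every $s\in\cO_E$. For $r$ small enough the following hold.

(1) Suppose $\gamma\equiv(1+s^hc)\gamma'\bmod s^{h+1}$, where $c$ is a cocycle,
$\gamma'$ is a potentially crystalline representation over $E[s]/s^{h+1}$, and
$1\le h<[E:\Qp]$. Then $(N_y(c))_{y\in\Sigma}$ is cluster-nilpotent. If $h=1$ and
$\gamma'$ is constant, the choice of $r$ depends only on $\rho$.

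(2) Suppose $E\ne\Qp$ and $\nu\ne0$. Then the tangent class $c$ of $\gamma$
satisfies $\sum_\sigma m_\sigma\,\kappa(\nu,N_\sigma(c))=0$.
\end{prop}

In (2) we view $\nu$ as an $I_K$-invariant horizontal section of $D(\fg)[1/t]$.

\begin{proof}
Rescale $s$ by a power of $p$, so that $\gamma$ maps into the affinoid $U$ of
Proposition \ref{prop:bound}. This multiplies $c$ by a nonzero constant.

Take a cluster with children $\fs_1,\dots,\fs_l$, and let $B$ be the smallest
closed disc containing it. The children lie in distinct residue discs of $B$.
Choose an affine coordinate $x$ such that $B=\{|x|\le1\}$ and the disc $|x|<1$
contains no child. Let $x_i$ be the root of unity of order prime to $p$ in the
residue disc of $\fs_i$. For small $\varepsilon$ the domain $\Omega$ lies in
$\bA$ and contains no zero of $t$. By Proposition \ref{prop:bound} and Lemma
\ref{lem:amice}, the connection on $D(V_\gamma)$ over $\Omega$ is
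$[E:\Qp]$-moderate.

(1) The functor $D$ is exact, so it respects Baer sums. Hence modulo $s^{h+1}$
the connections of $\gamma$ and $\gamma'$ differ by $s^h\omega_c$. The
representation $\gamma'|_{G_L}$ is crystalline, so its connection is trivial on
$\Omega$ by (D5). The residue theorem gives $\res_i\omega_c=N_{\fs_i}$. By Lemma
\ref{lem:formal} (1), the $N_{\fs_i}$ generate a Lie subalgebra of $\fg_{\bC}$
consisting of nilpotent elements. Such a subalgebra lies in the nilradical of a
Borel subalgebra.

(2) For each circle $|T|=R$ in $\bA$ which carries zeros of $t$, take
$B=\{|T|\le R\}$. Choose $x$ so that $T=0$ is the point $x_1=1$; then
$dT/T=\omega_1$. Modulo $s^2$ the connection is $d-\nu\omega_1+s\omega_c$. By
Lemma \ref{lem:formal} (2), the residues of the scalar form
$\kappa(\nu,\omega_c)$ at the zeros on this circle add up to $0$. The residue at
$y$ is $\kappa(\nu,N_y(c))$, which is constant on $I_K$-orbits. Now sum over the
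circles.
\end{proof}

\subsection{Example}
Let $G=\GL_2$ and $K=L=\Qp$. Let $\rho$ be crystalline with distinct weights.
Suppose the ratio $\lambda$ of the Frobenius eigenvalues is not $1$ or
$p^{\pm1}$, and the Hodge line is not an eigenline. In a suitable eigenbasis, a
Hodge--Tate direction $c$ which is not de Rham has, up to a scalar,
$$N_\sigma=\begin{bmatrix}1&-1\\1&-1\end{bmatrix}.$$
By \eqref{eq:inv}, $N_0=m_\sigma(p\Ad\Phi-1)^{-1}N_\sigma$. Thus
$$m_\sigma^{-2}\det N_0=\frac1{(p\lambda-1)(p\lambda^{-1}-1)}-\frac1{(p-1)^2}\ne0.$$
So $N_0$ is not nilpotent, and for $E\ne\Qp$ every arc in the direction $c$ has an
$E$-point which is not a de Rham limit. For other inertial types $N_0$ can vanish
in all Hodge--Tate directions, and then the smaller clusters are needed.

\section{A variant of the Berger--Liu theorem}

In this section we show that, at a general potentially crystalline point,
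cluster-nilpotent residues are zero.

\subsection{A dimension count}
Keep the notation above, with $\nu=0$. Let $Z$ be the centralizer of $\tau$ in
$G_{\bC}$, a reductive group with Lie algebra $\fz$. Let $\mathcal B$ be the flag
variety of $G_{\bC}$, and put
$$\cM=\Phi Z\times\textstyle\prod_\sigma\mathcal B.$$
For $z\in\bC^\times$, let $\cZ_z$ be the variety of tuples
$(\Phi',(\fb_\sigma),N_0,(N_\sigma))$ with $(\Phi',(\fb_\sigma))\in\cM$,
$N_0\in\fz$ and $N_\sigma\in\fb_\sigma$, subject to two conditions:
\begin{itemize}
\item the family $(N_y)_{y\in\Sigma}$ defined by
$N_{gy_\sigma}=\Ad\tau(g)N_\sigma$ is cluster-nilpotent;
\item $N_\Sigma=z\Ad(\Phi')N_0$.
\end{itemize}
The fibres of $\cZ_z\to\cM$ are cones. Let $\cM^{\mathrm{bad}}$ be the set of
points of $\cM$ over which the fibre of $\cZ_q$ is nonzero.

The proof of the next lemma is modelled on Ginzburg's proof that the global
nilpotent cone is isotropic \cite{Gi01}.

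\begin{lem}\label{lem:isotropic}
The set $\cM^{\mathrm{bad}}$ is closed, $Z$-stable and nowhere dense in $\cM$.
\end{lem}

\begin{proof}
It is the image of the projectivization of $\cZ_q$, so it is closed and
$Z$-stable, and it suffices to prove $\dim\cZ_q\le\dim\cM$.

Every point of $\Sigma$ is a child of some cluster, so every $N_y$ is nilpotent.
In particular $qN_0=\Ad(u)N_0$ for some $u\in Z$. Forgetting $\Phi'$ maps $\cZ_q$
and $\cZ_1$ to the same variety, and $\Phi'\mapsto\Phi'u$ identifies their fibres
over any given point. Hence $\dim\cZ_q=\dim\cZ_1$.

The form $\kappa$ is nondegenerate on $\fz$, and identifies $\fn_\sigma$ with the
cotangent space of $\mathcal B$ at $\fb_\sigma$. So we can embed $\cZ_1$ in
$T^*\cM$ in such a way that the Liouville form restricts to
$$\beta=\kappa(N_0,\Phi'^{-1}d\Phi')-\sum_\sigma m_\sigma\,\kappa(N_\sigma,d\fb_\sigma).$$
We show that $\beta$ vanishes generically on each component. Then $\cZ_1$ is
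isotropic, and the lemma follows. We may pass to a generically finite cover of a
dense open subset of the component.

Let $n$ be a map from a smooth variety to a single nilpotent orbit $O$. Write
$dn=[\xi,n]$ and put $\theta(n)=\kappa(n,\xi)$. This $1$-form does not depend on
$\xi$, because $n\in[\fg,n]$. For any map $g$ to $G$,
\begin{equation}\label{eq:theta}
\theta(\Ad(g)n)=\theta(n)+\kappa(n,g^{-1}dg).
\end{equation}
Up to sign, $\theta$ is the contraction of the symplectic form of $O$ with the
Euler vector field. If $\fn$ is the nilradical of a fixed Borel subalgebra, then
$O\cap\fn$ is conic and Lagrangian \cite[Theorem 3.3.7]{CG97}, so $\theta$
vanishes on it. By \eqref{eq:theta} we deduce that
$\theta(n)=\kappa(n,d\fb)$ whenever $n$ lies in the nilradical of a varying Borel
subalgebra $\fb$.

This expression is linear in $n$. So, by cluster-nilpotence, $\theta(N_\fs)$ is
the sum of the $\theta(N_{\fs'})$ over the children $\fs'$ of $\fs$. Induction on
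clusters gives
$$\theta(N_\Sigma)=\sum_{y\in\Sigma}\theta(N_y)
=\theta(N_0)+\sum_\sigma m_\sigma\,\kappa(N_\sigma,d\fb_\sigma).$$
On $\cZ_1$ we also have $\theta(N_\Sigma)=\theta(N_0)+\kappa(N_0,\Phi'^{-1}d\Phi')$
by \eqref{eq:theta}. Therefore $\beta=0$.
\end{proof}

\subsection{General points}
Call a de Rham point $\rho$ \textit{unobstructed} if
$D_{\cris}(\fg(1))^{\varphi=1}=0$. Let $X_\rho\subset X$ be the space of de Rham
representations whose Hodge--Tate cocharacters and pair $(\tau,\nu)$ are conjugate
to those of $\rho$. When $\nu=0$, it is the potentially crystalline deformation
space containing $\rho$. We use the same field $L$ at all points of $X_\rho$.

\begin{dfn}
A regular de Rham point $\rho$ is \textit{general} if it is unobstructed and
satisfies one of the following:
\begin{itemize}
\item $\nu=0$, and $(\Phi,(\fb_\sigma))\notin\cM^{\mathrm{bad}}$ for every choice
of $\Sigma$ and of the $y_\sigma$;
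\item $\nu\ne0$, and $\nu\notin\fb_\sigma$ for every $\sigma$.
\end{itemize}
\end{dfn}

\begin{lem}\label{lem:general}
Let $\rho\in X(E)$ be regular and de Rham. The points of $X_\rho$ which are not
general lie in a countable union of nowhere dense analytic subsets. In
particular, $\rho$ is a limit of general points of $X_\rho(E)$.
\end{lem}

\begin{proof}
There are only countably many choices of $\Sigma$ and the $y_\sigma$, and a
nonzero nilpotent element does not lie in every Borel subalgebra. So the first
assertion follows from Lemma \ref{lem:isotropic} and Lemma \ref{lem:stratum}.
Since $X_\rho$ is smooth, a nowhere dense analytic subset meets the manifold
$X_\rho(E)$ in a closed set with empty interior. Now apply Baire's theorem.
\end{proof}

\begin{thm}\label{thm:rigid}
Let $\rho$ be a general potentially crystalline point. Let $S$ be a reduced
irreducible rigid space, and let $S\to X$ be a morphism whose image contains
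$\rho$ and consists of de Rham limits. Then $S$ maps into $X_\rho$.
\end{thm}

\begin{proof}
Otherwise the preimage of $X_\rho$ is a nowhere dense analytic subset of $S$.
Choose a curve through a point above $\rho$ which is not contained in this subset,
and normalize it. After enlarging $E$, we obtain an arc $\gamma$ of de Rham limits
with $\gamma(0)=\rho$ which does not lie in $X_\rho$.

Let $h\ge1$ be the largest integer such that $\gamma\bmod s^h$ lies in $X_\rho$.
Enlarge $E$ again, so that $[E:\Qp]>h$. Since $X_\rho$ is smooth,
$\gamma\bmod s^h$ lifts to $\gamma'\in X_\rho(E[s]/s^{h+1})$. Write
$\gamma\equiv(1+s^hc)\gamma'$. By the choice of $h$, the class $c$ is not in
$H^1_f(K,\fg)$, which equals $H^1_g(K,\fg)$ by Lemma \ref{lem:unobs}. So
$N(c)\ne0$. By Proposition \ref{prop:main} (1) and \eqref{eq:inv}, the residues of
$c$ form a nonzero point of $\cZ_q$ over $(\Phi,(\fb_\sigma))$. This is impossible,
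because $\rho$ is general.
\end{proof}

\section{Mod $p^n$ representations with no de Rham lift}

\subsection{The local theorem}

\begin{thm}\label{thm:local}
Assume $E\ne\Qp$.

(1) Let $\rho\in X(E)$ be regular and de Rham. Every neighbourhood of $\rho$ in
$X(E)$ contains a Hodge--Tate representation, with the same Hodge--Tate
cocharacters, which is not a de Rham limit.

(2) The de Rham points are nowhere dense in the set of Hodge--Tate regular points
of $X(E)$, and also in that of $X(\bQp)$.
\end{thm}

\begin{proof}
(1) By Lemma \ref{lem:general} we may assume that $\rho$ is general. Let
$H\subset H^1(K,\fg)$ be the subspace on which the Sen weights are constant to
first order. By Lemma \ref{lem:unobs}, $N$ maps $H\otimes_E\bC$ onto
$\bigoplus_\sigma\fn_\sigma$. This space is nonzero, since $G$ is not a torus.

If $\nu=0$, choose $c\in H$ with $N(c)\ne0$. As $\rho$ is general, the residues of
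$c$ are not cluster-nilpotent. If $\nu\ne0$, then
$\nu\notin\fb_\sigma=\fn_\sigma^\perp$, so we can choose $c\in H$ with
$\sum_\sigma m_\sigma\kappa(\nu,N_\sigma(c))\ne0$.

By Lemma \ref{lem:unobs} there is an arc $\gamma$ through $\rho$, inside the given
neighbourhood, which consists of Hodge--Tate representations with the same
cocharacters and whose tangent class is a nonzero multiple of $c$. In both cases
the conclusion of Proposition \ref{prop:main} fails (take $h=1$ and $\gamma'$
constant). So $\gamma(s)$ is not a de Rham limit for some $s\in\cO_E$.

(2) Suppose the de Rham points were dense in a nonempty open set. That set
contains a de Rham point, which is defined over some finite extension other than
$\Qp$. By (1) it also contains a point which is not a de Rham limit, a
contradiction.
\end{proof}

\subsection{Crystalline points}
For the global application we cannot move $\rho$ to a general point. The following
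explicit criterion takes the place of Lemma \ref{lem:isotropic}. The condition on
Borel subgroups holds, for instance, for the lifts of $G$-irreducible
representations constructed in \cite{Lin20}.

\begin{lem}\label{lem:explicit}
Let $\rho\in X(E)$ be regular and crystalline, with image not contained in a Borel
subgroup of $G_E$, and take $L=K$. Let $H\subset H^1(K,\fg)$ be a subspace with
$N(H\otimes_E\bC)=\bigoplus_\sigma\fn_\sigma$. Then the residues of some $c\in H$
are not cluster-nilpotent.
\end{lem}

\begin{proof}
Suppose the contrary. By Zariski density, the residues of every
$c\in H\otimes_E\bC$ are cluster-nilpotent. Choose a linear section of $N$, so that
$N_0$ becomes a linear function of $(N_\sigma)\in\bigoplus\fn_\sigma$. Here $\tau$
is trivial, and \eqref{eq:inv} reads
$$(q\Ad\Phi-1)N_0=\textstyle\sum_\sigma m_\sigma N_\sigma.$$

First let a single $N_\sigma$ be nonzero, and let it be regular nilpotent. Consider
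the cluster $\Sigma\cap\{|T|\le|y_\sigma|\}$. One child has sum $N_0$, and another
has sum a positive multiple of $N_\sigma$. Since $N_\sigma$ lies in only one Borel
subalgebra, $N_0\in\fn_\sigma$. By density, $N_\sigma\mapsto N_0$ maps $\fn_\sigma$
to itself. The displayed equation shows that this map is bijective and that
$\Ad(\Phi)\fn_\sigma=\fn_\sigma$.

Consequently every element of $\sum_\sigma\fn_\sigma\subset\fg_{\bC}$ is a value of
$N_0$, and so is nilpotent. Then $\kappa$ vanishes on this subspace, so it lies in
each $\fb_\sigma$, hence in each $\fn_\sigma$. Thus the $\fn_\sigma$ are all equal,
and $\Phi$-stable. This means that $\Fil^1D_{\dR}(\fg)$ is spanned by a
$\varphi$-submodule $D'$ of $D_{\cris}(\fg)$.

Weak admissibility gives $t_N(D')\ge t_H(D')$. But $D'$ carries the largest Hodge
numbers, and the Newton polygon of $D_{\cris}(\fg)$ lies above the Hodge polygon
with the same endpoints, so $t_N(D')\le t_H(D')$. Hence $D'$ comes from a
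subrepresentation of $\fg$. The comparison isomorphism is a tensor isomorphism, so
this subrepresentation is the nilradical of a Borel subalgebra. Its normalizer is a
Borel subgroup containing the image of $\rho$, a contradiction.
\end{proof}

\subsection{Number fields}
Assume $G$ is semisimple. Let $F$ be a totally real field, and let $S$ be a finite
set of places containing those above $p$ and $\infty$. A representation
$\rho:G_{F,S}\to G(\cO_E)$ is \textit{odd} if every complex conjugation has a fixed
space of dimension $\dim\mathcal B$ in $\fg$. Write $H^1_g(G_{F,S},\fg)$ for the
classes which are de Rham at all places above $p$. The Bloch--Kato conjecture
predicts that it vanishes for pure geometric $\rho$, and this is known for many
automorphic $\rho$ \cite{NT23}.

\begin{thm}\label{thm:global}
Let $E\ne\Qp$. Let $\rho:G_{F,S}\to G(\cO_E)$ be odd, and de Rham and Hodge--Tate
regular above $p$. Assume
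\begin{itemize}
\item[(i)] $H^1_g(G_{F,S},\fg)=0$; and
\item[(ii)] at some place $v_0\mid p$, $\rho$ is crystalline and its local image is
not contained in a Borel subgroup of $G_E$.
\end{itemize}
Then for every $n$ there exist $\rho':G_{F,S}\to G(\cO_E)$, Hodge--Tate with the same
cocharacters as $\rho$, and an integer $m$, such that $\rho'\equiv\rho\bmod p^n$ and
no lift $G_F\to G(\bZp)$ of $\rho'\bmod p^m$ is de Rham at $v_0$.
\end{thm}

\begin{proof}
By (i), the maps \eqref{eq:N} at the places above $p$ embed
$H^1(G_{F,S},\fg)\otimes_E\bC$ in $\bigoplus_{v,\sigma}\fb_{v,\sigma}$, a space of
dimension $[F:\mathbb Q]\dim\fb$. By oddness, the global Euler characteristic formula
reads $h^1=h^0+h^2+[F:\mathbb Q]\dim\fb$. So $h^2=0$ and the embedding is an
isomorphism.

As in Lemma \ref{lem:unobs}, the global framed deformation space is therefore smooth
at $\rho$, and so is the fibre of its Sen map. The tangent classes of this fibre,
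tensored with $\bC$, map onto $\bigoplus_{v,\sigma}\fn_{v,\sigma}$. By Lemma
\ref{lem:explicit}, one of these classes has residues at $v_0$ which are not
cluster-nilpotent. Take a small arc in the fibre in that direction. By Proposition
\ref{prop:main} (1), it has an $E$-point $\rho'$ whose restriction to $G_{F_{v_0}}$ is
not a de Rham limit.
\end{proof}

\appendix
\section{Appendix: Deformation spaces in characteristic zero}\label{app}

The completed local ring of $X$ at $\rho\in X(E)$ is the framed deformation ring of
$\rho$ over $E$. In particular $X$ is smooth at $\rho$ if $H^2(K,\fg)=0$. We use the
following results of Kisin \cite[\S\S2.7, 3.3]{Ki08} and Bellovin--Gee
\cite[\S\S2--3]{BG19}. They concern only generic fibres, and need no hypothesis on $p$.
\begin{itemize}
\item The potentially semistable, respectively potentially crystalline,
representations with given inertial type and Hodge--Tate cocharacters form a closed
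subspace of $X$. It represents that condition on finite $E$-algebras.
\item The map from this subspace to the stack of filtered
$(\varphi,N,\operatorname{Gal}(L/K))$-modules with $G$-structure (with $N=0$ in the
second case) is formally smooth. After extending scalars, such a module is a
Weil--Deligne representation together with one flag for each $\sigma$.
\item The scheme of $G$-valued Weil--Deligne representations trivial on $I_L$ is
equidimensional of dimension $\dim G$. Its unobstructed locus is open and dense.
\end{itemize}

\begin{lem}\label{lem:stratum}
Let $\rho\in X(E)$ be regular and de Rham. Let $Z$ be the centralizer of
$(\tau,\nu)$, and let $\cM=\Phi Z\times\prod_\sigma\mathcal B$. Then $X_\rho$ is smooth
over $E$, and after extending scalars it is formally smooth over $[\cM/Z]$. The
obstructed points form a nowhere dense analytic subset of $X_\rho$.
\end{lem}

\begin{proof}
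The Weil--Deligne representations whose pair $(\tau,\nu)$ lies in the given conjugacy
class form a bundle over $G/Z$ with fibre $\Phi Z$. This stratum is defined over $E$,
because $\rho$ is. It is smooth of dimension $\dim G$, so the unobstructed points are
dense in it. Now pull back along the formally smooth map above.
\end{proof}

The invariant polynomials of the Sen operator vary analytically \cite{Se88, BC08}.
They define the \textit{Sen map}
$X\to(\operatorname{Res}_{K/\Qp}\fg/\!/G)_E$.

\begin{lem}\label{lem:unobs}
Let $\rho\in X(E)$ be regular, de Rham and unobstructed.

(1) We have $H^2(K,\fg)=0$ and $H^1_f(K,\fg)=H^1_g(K,\fg)$, and the map \eqref{eq:N} is
surjective.

(2) The fibre of the Sen map through $\rho$ is smooth at $\rho$. Its tangent classes
form a subspace $H$ with $H\otimes_E\bC=N^{-1}(\bigoplus_\sigma\fn_\sigma)$. Its points
are Hodge--Tate, with the same cocharacters as $\rho$.
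\end{lem}

\begin{proof}
(1) The first two assertions follow from local duality and \cite[\S3]{BK90}, since
$\fg$ is self-dual. The dimension formulas there give
$\dim H^1=h^0+[K:\Qp]\dim\fg$ and $\dim H^1_f=h^0+[K:\Qp]\dim\mathcal B$. So
$H^1/H^1_g$ has the dimension of $\bigoplus_\sigma\fb_\sigma$.

(2) The Sen operator of $\rho$ is regular semisimple. So the differential of the Sen map
is $c\mapsto(N_\sigma(c)\bmod\fn_\sigma)_\sigma$, followed by an isomorphism. It is
surjective by (1), and $X$ is smooth at $\rho$. Finally, an element of $\fg_{\bC}$ with
the same invariants as a regular semisimple element is conjugate to it.
\end{proof}

\end{document}
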